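\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Hn}{\mathcal{H}_n}
\newcommand{\W}{\mathcal{W}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\numberwithin{equation}{section}
\title{Rigid characteristic classes in Hopf cyclic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The periodic Hopf cyclic cohomology of the Connes--Moscovici Hopf
  algebra $\Hn$ relative to $SO(n)$ consists of the universal
  characteristic classes of foliations of codimension $n$.  We prove
  that exponentially many of the rigid secondary classes, those which
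  are invariant under deformation, are linearly independent on
  Haefliger's classifying space.  They therefore remain independent
  under the characteristic map of Connes and Moscovici.  In
  particular, for $n=5$ and for every $n\geq 7$ there are foliations
  of codimension $n$ on which a rigid secondary class of $H^*(WO_n)$
  is non-zero.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove a non-vanishing theorem for the rigid secondary
classes of foliations, and hence for the corresponding Hopf cyclic
classes.  Let $p_k$ denote the Pontryagin forms of the normal bundle
of a foliation of codimension $n$, and let $h_i$ ($i$ odd) denote the
transgressions of the odd Chern forms.  A partition $J$ of an integer
$|J|$ into $\ell$ even parts determines a monomial symmetric function
$m_J$ of the Pontryagin roots, which is a polynomial in the $p_k$.  We
show that the classes
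\begin{align*}
  h_{i_1}\cdots h_{i_s}\, m_J \qquad\text{with}\qquad
  |J|+\ell\leq n,\qquad n-|J|<i_1<\cdots<i_s\leq n-2\ell
\end{align*}
are linearly independent in $H^*(B\Gamma_n;\R)$
(Theorem~\ref{Independence}).  There is a similar statement for their
products with the Euler class.  Such a class is rigid as soon as
$i_1+|J|\geq n+2$.  The first case of the theorem which concerns a
rigid secondary class gives
\begin{align*}
  h_3\,p_1^2\neq 0\quad\text{in}\quad H^{13}(B\Gamma_5;\R).
\end{align*}
The foliations we use are explicit and real analytic, and they
preserve a transverse volume.

Our starting point is the bivariant Hopf cyclic cohomology of Kaygun
and Khalkhali \cite{KK}.  Their groups are modelled on the receptacles
of the Chern--Connes character, and with one variable fixed they
specialize to the Hopf cyclic cohomology of Connes and Moscovici
\cite{CM1}.  A class in that theory can contribute to an index formula
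only if it survives the characteristic map of some action.  For the
Hopf algebras $\Hn$, for which the theory was invented, deciding which
classes survive is the same as deciding which classes of Bott and
Haefliger \cite{BH} are non-trivial
(Proposition~\ref{Translation}).  This problem goes back to 1972.  The
independence of all the classes was announced by Fuchs \cite{Fuchs},
but as far as we know no complete proof has appeared.  We refer to
\cite{HurderSurvey} for a survey.

Heitsch \cite{Heitsch1} divided the secondary classes into variable
and rigid ones.  Many variable classes are known to be independent, by
work of Thurston \cite{Thurston1}, Kamber and Tondeur \cite{KT}, Baker
\cite{Baker} and Heitsch \cite{Heitsch2}.  Much less is known about
the rigid ones.  The closest earlier results are due to Hurder, who
used homotopy theory to detect rigid classes of foliations with a
\emph{framed} normal bundle \cite{HurderFramed} and of transversely
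\emph{holomorphic} foliations \cite{HurderHolomorphic}.  Those classes
depend on the extra structure.  To our knowledge, no rigid secondary
class in $H^*(WO_n)$, where the classes are defined for all real
foliations, was previously known to be non-trivial in any codimension.

A count of dimensions shows where the difficulty lies.  A flat bundle
on which $h_i$ is non-zero takes up at least $i$ transverse
directions.  By Bott's vanishing theorem, a foliation on which $m_J$
is non-zero takes up at least $|J|$.  A product of the two therefore
has $i+|J|\leq n$, and in that range $h_im_J$ is not even a cocycle.
We make the same transverse directions serve both purposes.  A linear
group acts on $\R^m$ and carries the classes of Borel \cite{Borel}.
At the same time $\R^m$ parametrizes a family of flat line bundles,
the Poincar\'e family used by Lusztig in \cite{Lusztig}, and this
family carries the Pontryagin classes.

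We do not prove that all the classes of Bott and Haefliger are
independent.  Our method does not reach the classes with $|J|=n$ or
those containing an odd Chern form, and it leaves the existence of
non-trivial rigid secondary classes open in codimensions $3$, $4$ and
$6$.  In codimensions $1$ and $2$ there are no such classes in
$H^*(WO_n)$.

The paper is arranged as follows.  Section~\ref{Classes} recalls the
secondary classes and their relation to Hopf cyclic cohomology.  In
Section~\ref{Foliations} we construct the foliations and compute their
characteristic forms.  In Section~\ref{GroupCohomology} we show that
the forms which arise are independent in the cohomology of the
symmetry group.  Section~\ref{Rigid} contains the main theorem, its
consequences, and an example on a closed manifold.

Cohomology has real coefficients throughout, except for cyclic
cohomology, which is taken over $\CC$.  Groups of symmetries carry the
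discrete topology.  We write $B\Gamma_n$ for the classifying space of
smooth Haefliger structures of codimension $n$, and $B\Gamma_n^+$ for
its transversely oriented double cover.

\section{Secondary classes and the characteristic map}
\label{Classes}

This section collects known facts and fixes our notation.

\begin{defn}
  Give $c_i$ degree $2i$ and weight $i$.  The differential graded
  algebra $WO_n$ is
  \begin{align*}
    WO_n=\Lambda(h_i:\ i\text{ odd},\ i\leq n)\otimes
    \R[c_1,\ldots,c_n]/(\text{weight}>n),\qquad dh_i=c_i .
  \end{align*}
  We put $p_k=c_{2k}$, and $h_I=h_{i_1}\cdots h_{i_s}$ for a set
  $I=\{i_1<\cdots<i_s\}$ of odd integers.
\end{defn}

Let $\nu$ be the normal bundle of a foliation of codimension $n$.
Choose a Bott connection $\nabla^b$ on $\nu$, that is, a connection
for which the sections pulled back from a local transversal are
parallel along the leaves.  Choose also a connection $\nabla^r$ which
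preserves a metric on $\nu$.  For a connection $\nabla$ with curvature
$\Omega$, let $c_i(\nabla)$ be the part of $\det(1+\Omega/2\pi)$ of
degree $2i$.  The assignment
\begin{align}\label{CharacteristicForms}
  c_i\mapsto c_i(\nabla^b),\qquad
  h_i\mapsto\int_{[0,1]}c_i\big(t\nabla^b+(1-t)\nabla^r\big)
\end{align}
is a morphism from $WO_n$ to the de Rham complex, and its effect on
cohomology does not depend on the choices \cite{Bott}.  The
construction extends to \'etale groupoids and their classifying spaces
\cite{BSS, CrM}.  When the groupoid preserves the two connections and
the metric, the classes are still represented by the invariant forms
(\ref{CharacteristicForms}).

For transversely oriented foliations of even codimension there is also
the Euler class $\chi$ of $\nu$.  We put $\W_n=H^*(WO_n)$ for $n$ odd
and $\W_n=H^*(WO_n)\oplus\chi H^*(WO_n)$ for $n$ even.  This is the
Gelfand--Fuchs cohomology of formal vector fields relative to $SO(n)$,
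and the construction above defines the homomorphism of Bott and
Haefliger \cite{BH}
\begin{align*}
  \Delta:\W_n\longrightarrow H^*(B\Gamma_n^+).
\end{align*}

\begin{defn}
  A class in $H^*(WO_n)$ is called rigid if it lies in the image of
  the restriction map $H^*(WO_{n+1})\to H^*(WO_n)$.
\end{defn}

By \cite{Heitsch1}, a rigid class takes the same value on all members
of a smooth one-parameter family of foliations.

\begin{defn}\label{Triples}
  Let $J=(j_1\geq\cdots\geq j_\ell)$ be a possibly empty sequence of
  positive even integers.  Put $\ell(J)=\ell$ and $|J|=\sum_a j_a$.
  The monomial symmetric function with leading term $t_1^{j_1}\cdots
  t_\ell^{j_\ell}$ is a polynomial in the elementary symmetric
  functions $\sigma_k(t_1^2,t_2^2,\ldots)$.  We let $m_J$ be the same
  polynomial in the $p_k$.  It has weight $|J|$.

  A triple $(\epsilon,I,J)$ consists of such a $J$ with $|J|\leq n$, a
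  possibly empty set $I$ of odd integers $i$ with $n-|J|<i\leq n$, and
  a number $\epsilon\in\{0,1\}$ which is $0$ if $n$ is odd.  The
  triple is called admissible if
  \begin{align}\label{Admissible}
    |J|+(1+\epsilon)\ell(J)\leq n\qquad\text{and}\qquad
    i\leq n-2\ell(J)\ \text{ for all } i\in I .
  \end{align}
\end{defn}

For every triple, $c_im_J$ has weight greater than $n$ when $i\in I$.
Hence $h_Im_J$ is a cocycle, and we obtain a class $\chi^\epsilon
h_Im_J\in\W_n$.  If $I\neq\emptyset$, the expression $h_Im_J$ is also
a cocycle of $WO_N$ for $n\leq N<\min I+|J|$.  In particular it is
rigid when $\min I+|J|\geq n+2$.

We now turn to the Hopf algebra $\Hn$, with its modular character
$\delta$.  Its Hopf cyclic cohomology relative to $SO(n)$ is that of
the module coalgebra $C=\Hn\otimes_{U(\mathfrak{so}_n)}\CC$ with
coefficients in $\CC_\delta$ \cite{CM2}.  By the Specialization
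theorem of \cite{KK} this is the bivariant group $HC^*_{\rm
Hopf}(\CC,C;\CC,\CC_\delta)$.  We denote the periodic version by
$HP^*(\Hn,SO(n))$.  Let $G$ be the group of orientation preserving
diffeomorphisms of $\R^n$, and let $P$ be the quotient of the oriented
frame bundle of $\R^n$ by $SO(n)$.  The action of $\Hn$ on the crossed
product of the frame bundle by $G$ gives the characteristic map
\begin{align*}
  \gamma:HP^*(\Hn,SO(n))\longrightarrow HP^*\big(C_c^\infty(P)\rtimes G\big).
\end{align*}

\begin{prop}\label{Translation}
  There is an isomorphism $\Theta:\W_n\otimes\CC\to HP^*(\Hn,SO(n))$
  which carries $\ker(\Delta)\otimes\CC$ onto $\ker(\gamma)$.
\end{prop}

\begin{proof}
  The isomorphism is due to Connes and Moscovici \cite{CM1}; see also
  \cite{Moscovici}.  By its construction, $\gamma\Theta$ is the
  composite
  \begin{align*}
    \W_n\otimes\CC\xrightarrow{\Delta}H^*(B\Gamma_n^+;\CC)
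    \longrightarrow H^*(EG\times_GP;\CC)
    \xrightarrow{\Phi}HP^*\big(C_c^\infty(P)\rtimes G\big),
  \end{align*}
  where $\Phi$ is the map of Connes.  The latter is the inclusion of a
  direct summand \cite[III.2.$\delta$]{Connes}, \cite{BN}.  Since $P$
  is contractible, the middle arrow is induced by $BG\to
  B\Gamma_n^+$, which is a homology equivalence by Segal's theorem
  \cite{Segal}.
\end{proof}

\section{Foliations with arithmetic symmetry}
\label{Foliations}

In this section we fix integers $m\geq 1$ and $\ell\geq 0$.  We
construct a foliation of codimension $n=m+2\ell$ with a large group of
symmetries, and we compute its characteristic forms.

Let $\Sigma$ be the $2$--sphere with one cone point of order two.  It
is the oriented orbifold glued from $\CC$ and $\CC/\{\pm1\}$, with
coordinates $z$ and $w$, by $z=w^{-2}$.  The group $\R/\Z$ acts on it
by
\begin{align*}
  z\mapsto e^{2\pi it}z,\qquad w\mapsto e^{-\pi it}w .
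\end{align*}
Let $R$ be the generating vector field, and let
$\varphi=\arg(z)/2\pi$.  We fix an invariant metric on $\Sigma$.

The unit tangent bundle $U\Sigma$ is a manifold.  Let $\alpha$ be the
Levi-Civita connection form on it, normalized so that $d\alpha$ is the
Euler form.  Then $\alpha$ takes the value $-1$ on the generator of
the fibrewise rotation of period one.  Lifting $R$ to $U\Sigma$, we
obtain an invariant function $\mu=\alpha(R)$ on $\Sigma$.  Cartan's
formula gives $d\mu=-\iota_Rd\alpha$.  At the two fixed points $R$
turns the tangent plane with speeds $1$ and $-1/2$.  Therefore
\begin{align}\label{Moment}
  d\alpha=d\mu\wedge d\varphi\ \text{ away from the fixed points},\qquad
  \mu(0)=-1,\qquad \mu(\infty)=\tfrac12 .
\end{align}

\begin{defn}
  Let $S_m$ be the space of positive definite symmetric $m\times m$
  matrices of determinant one, on which $SL_m(\R)$ acts by $g\cdot
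  x=(g^{-1})^{T}xg^{-1}$.  We put
  \begin{align*}
    U=\R^m\oplus\big((\R^m)^*\big)^\ell,\qquad X=S_m\times U,\qquad
    Y=X\times\Sigma^\ell,\qquad T=\R^m\times\Sigma^\ell .
  \end{align*}
  A point of $Y$ is written $(x,\xi,\eta_a,z_a)$, where $1\leq
  a\leq\ell$.  We foliate $Y$ by the fibres of the projection
  $\pi:Y\to T$, $\pi(x,\xi,\eta_a,z_a)=(\xi,z_a)$.  We let $\Pi$ be
  the set of transformations
  \begin{align}\label{Action}
    (x,\xi,\eta_a,z_a)\longmapsto
    \big(g\cdot x,\ g\xi+k,\ (\eta_a+l_a)g^{-1},\
         e^{2\pi i(l_a(\xi)+r_a)}z_a\big)
  \end{align}
  of $Y$ with $g\in SL_m(\Q)$, $k\in\Q^m$, $l_a\in(\Q^m)^*$ and
  $r_a\in\Q/\Z$.
\end{defn}

The transformation with data $(g,k,l_a,r_a)$, followed by the one with
data $(g',k',l'_a,r'_a)$, has data
\begin{align*}
  \big(g'g,\ g'k+k',\ l_a+l'_ag,\ r_a+r'_a+l'_a(k)\big).
\end{align*}
Thus $\Pi$ is a group.  Its action on $X$ gives an extension
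\begin{align}\label{Extension}
  1\longrightarrow(\Q/\Z)^\ell\longrightarrow\Pi\longrightarrow
  U_\Q\rtimes SL_m(\Q)\longrightarrow 1,
\end{align}
where $U_\Q$ is the group of rational points of $U$, acting by
translations.  Each element of $\Pi$ covers a real analytic
diffeomorphism of $T$ which preserves the orientation and the product
volume.  So $\Pi$ preserves the foliation.

Let $Y_\Pi$ be the classifying space of the \'etale groupoid defined
by the action of $\Pi$ on the orbifold $Y$.  It is the homotopy
quotient of the manifold $X\times(U\Sigma)^\ell$ by the discrete group
$\Pi$ and the torus of fibrewise rotations.  Its cohomology is that of
the double complex $C^*(\Pi;\Omega^*(Y))$ of group cochains with
values in differential forms.  The foliation defines a map
\begin{align*}
  f:Y_\Pi\longrightarrow B\Gamma_n^+ .
\end{align*}

We will use the forms
\begin{align*}
  \lambda_a=\eta_a(d\xi)=\sum_{i=1}^m\eta_{a,i}\,d\xi_i,\qquad
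  \omega_a=-d\lambda_a=\sum_{i=1}^m d\xi_i\wedge d\eta_{a,i}.
\end{align*}
The transformation (\ref{Action}) pulls $\lambda_a$ back to
$\lambda_a+l_a(d\xi)$.  Hence $\omega_a$ is invariant.

A subscript $a$ on $R$, $\alpha$, $\mu$ or $\varphi$ will refer to the
$a$--th copy of $\Sigma$.  Let $F_a$ be the pull-back to $Y$ of the
tangent bundle of that copy.  With $F=\bigoplus_aF_a$ and
$V=Y\times\R^m$, the normal bundle $\nu=\pi^*(TT)$ lies in an
equivariant exact sequence
\begin{align*}
  0\longrightarrow F\longrightarrow\nu\longrightarrow V\longrightarrow 0 .
\end{align*}

\begin{lem}\label{Connections}
  The bundle $\nu$ has a $\Pi$--invariant Bott connection $\nabla^b$,
  and a $\Pi$--invariant connection $\nabla^r$ preserving a
  $\Pi$--invariant metric, with the following properties.  Both
  preserve $F$.  On $F$ both induce the same connection, which is a
  direct sum of metric connections on the $F_a$ with Euler forms
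  \begin{align}\label{EulerForm}
    e_a=d\mu_a\wedge(d\varphi_a-\lambda_a)+\mu_a\omega_a .
  \end{align}
  On $V$ they induce $d$ and $d+\frac12x^{-1}dx$ respectively.
\end{lem}

\begin{proof}
  The transformation (\ref{Action}) pulls $\alpha_a$ back to
  $\alpha_a+\mu_a\,l_a(d\xi)$.  Hence $\alpha_a-\mu_a\lambda_a$ is an
  invariant connection form on the unit circle bundle of $F_a$.  By
  (\ref{Moment}) its differential is (\ref{EulerForm}).  Let
  $\nabla^F$ be the direct sum of these connections.  Since
  $\lambda_a$ vanishes on the leaves, sections of $F$ pulled back from
  $T$ are $\nabla^F$--parallel along the leaves.

  For $v\in\R^m$ put $\tilde v=v+\sum_a\eta_a(v)R_a\in\nu$.  The
  transformation (\ref{Action}) preserves $R_a$ and sends $v$ to
  $gv+\sum_al_a(v)R_a$.  It therefore sends $\tilde v$ to
  $gv+\sum_a(\eta_a+l_a)(v)R_a$, which is $\widetilde{gv}$ at the
  image point.  So $v\mapsto\tilde v$ is an invariant splitting, and
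  we use it to identify $\nu$ with $F\oplus V$.

  The metric $v^Txv$ on $V$ is invariant, and it is preserved by the
  invariant connection $d+\frac12x^{-1}dx$.  We let $\nabla^r$ be the
  direct sum of this connection and $\nabla^F$.

  The formula $A(v)=\sum_ad\eta_a(v)\,R_a$ defines an invariant
  $1$--form $A$ with values in ${\rm Hom}(V,F)$.  We put
  $\nabla^b=(\nabla^F\oplus d)+A$.  Let $Z$ be tangent to a leaf.  The
  constant section $v=\tilde v-\sum_a\eta_a(v)R_a$ of $\nu$ satisfies
  \begin{align*}
    \nabla^b_Zv=A_Z(v)-\sum_aZ\big(\eta_a(v)\big)R_a=0 .
  \end{align*}
  These sections, together with the sections of $F$ pulled back from
  $T$, span $\nu$.  Thus $\nabla^b$ is a Bott connection.
\end{proof}

Let $b_i$ be the form which (\ref{CharacteristicForms}) assigns to
$h_i$ for the pair of connections $d$ and $d+\frac12x^{-1}dx$ on $V$.
For $m$ even, let $\chi_V$ be the Euler form of the second connection.
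These are $SL_m(\R)$--invariant forms on $S_m$.  We have $b_1=0$
because $\det x=1$, and $b_i=0$ for $i>m$.

\begin{prop}\label{Forms}
  Put $\sigma_k=\sigma_k(e_1^2,\ldots,e_\ell^2)$.  The homomorphism
  $f^*\Delta$ is represented in invariant forms on $Y$ by
  \begin{align*}
    p_k\mapsto\sigma_k,\qquad c_{2k+1}\mapsto 0,\qquad
    h_i\mapsto b_i+\sum_{0<2k<i}b_{i-2k}\,\sigma_k,\qquad
    \chi\mapsto\chi_V\,e_1\cdots e_\ell .
  \end{align*}
\end{prop}

\begin{proof}
  The connection $t\nabla^b+(1-t)\nabla^r$ over $Y\times[0,1]$
  preserves $F$, so its curvature is block triangular.  Its total
  Chern form is therefore the product of those of $F$ and of $V$.  The
  first factor is $\prod_a(1+e_a^2)$, which involves neither $t$ nor
  $dt$.  Restricting to $t=1$, where $V$ is flat, gives the first two
  formulas.  Integrating over $[0,1]$ gives the third.  The last
  formula is the Euler form of the direct sum $\nabla^r$.
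\end{proof}

\begin{lem}\label{Integration}
  Put $\kappa_j=2^{-j}-(-1)^j$, which is non-zero for $j\geq1$.
  Integration along the fibres of $Y\to X$ gives
  \begin{align*}
    \int_{\Sigma^\ell}e_1^{j_1}\cdots e_\ell^{j_\ell}
    =\kappa_{j_1}\cdots\kappa_{j_\ell}\;
     \omega_1^{j_1-1}\cdots\omega_\ell^{j_\ell-1}
  \end{align*}
  if every $j_a$ is positive, and $0$ if some $j_a$ is zero.
\end{lem}

\begin{proof}
  The form $e_a$ involves only the $a$--th copy of $\Sigma$, so we may
  integrate over one copy at a time.  The integral of $e_a^0=1$ is
  zero for reasons of degree.  For $j\geq 1$,
  formula~(\ref{EulerForm}) gives
  \begin{align*}
    e_a^j=d(\mu_a^j)\wedge(d\varphi_a-\lambda_a)\wedge\omega_a^{j-1}
          +\mu_a^j\omega_a^j .
  \end{align*}
  The part of degree two along $\Sigma$ is $d(\mu_a^j)\wedge
  d\varphi_a\wedge\omega_a^{j-1}$.  Its integral is
  $(\mu(\infty)^j-\mu(0)^j)\,\omega_a^{j-1}$, and we apply
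  (\ref{Moment}).
\end{proof}

\begin{rem}
  This lemma is the reason for the cone point.  On a smooth sphere the
  extreme values of $\mu$ are $\pm1$, and all even powers of $e_a$
  integrate to zero.
\end{rem}

\section{Cohomology of the symmetry group}
\label{GroupCohomology}

Since $X$ is contractible, $C^*(\Pi;\Omega^*(X))$ computes $H^*(\Pi)$,
and every closed invariant form on $X$ defines a class in $H^*(\Pi)$.
We show here that the forms found in Section~\ref{Foliations} give
independent classes.

Let $B_m$ be the algebra of $SL_m(\R)$--invariant forms on $S_m$.  We
need two published results about it.  The first is the classical
computation of the cohomology of the compact dual $SU(m)/SO(m)$; see
\cite{Borel, KT}.

\begin{prop}\label{InvariantForms}
  Every element of $B_m$ is closed.  A basis of $B_m$ is given by the
  forms $\chi_V^\epsilon b_I$, where $I$ is a set of odd integers
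  contained in $[3,m]$, $b_I=\prod_{i\in I}b_i$, and
  $\epsilon\in\{0,1\}$ is $0$ if $m$ is odd.  For odd $i$ with $3\leq
  i\leq m$, the form $b_i$ is a non-zero multiple of ${\rm
  Tr}\big((x^{-1}dx)^{2i-1}\big)$.
\end{prop}

The second is the case of $SL_m$ over $\Q$ of a theorem of Borel and
Yang \cite{BY} on the rational points of simply connected semisimple
groups.

\begin{thm}\label{BorelYang}
  The natural map $B_m\to H^*(SL_m(\Q))$ is an isomorphism.
\end{thm}

For a sequence $K=(k_1,\ldots,k_\ell)$ of non-negative integers we
write $\omega^K=\omega_1^{k_1}\cdots\omega_\ell^{k_\ell}$ and
$|K|=\sum_ak_a$.  The monomial $e^K$ is defined in the same way.

\begin{lem}\label{Monomials}
  The forms $\omega^K$ with $|K|\leq m$ are linearly independent in
  $\Lambda^*U^*$, and $\omega^K=0$ if $|K|>m$.
\end{lem}

\begin{proof}
  The form $\omega^K$ has degree $|K|$ in the $m$ differentials
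  $d\xi_i$, which proves the last claim.  It has degree $k_a$ in the
  differentials $d\eta_{a,i}$.  Distinct $K$ thus have distinct
  multidegrees, and it is enough to show that $\omega^K\neq0$ for
  $|K|\leq m$.  Choose disjoint subsets $E_a\subset\{1,\ldots,m\}$
  with $|E_a|=k_a$.  The coefficient of $\prod_a\prod_{i\in
  E_a}d\xi_i\wedge d\eta_{a,i}$ in $\omega^K$ is $\prod_ak_a!$.
\end{proof}

\begin{prop}\label{Detection}
  Let $\beta_K\in B_m$ be given for $|K|\leq m$.  If
  $\sum_K\beta_K\,\omega^K$ represents zero in $H^*(\Pi)$, then every
  $\beta_K$ is zero.
\end{prop}

\begin{proof}
  The kernel in (\ref{Extension}) is a union of finite groups and acts
  trivially on $X$.  We may therefore replace $\Pi$ by
  $\overline\Pi=U_\Q\rtimes SL_m(\Q)$.  The group $U_\Q$ is an
  increasing union of lattices, so the forms with constant
  coefficients give an isomorphism $\Lambda^qU^*\cong H^q(U_\Q)$.  The
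  Hochschild--Serre spectral sequence is then
  \begin{align*}
    E_2^{p,q}=H^p\big(SL_m(\Q);\Lambda^qU^*\big)
    \Longrightarrow H^{p+q}(\overline\Pi).
  \end{align*}
  It degenerates by the argument known as Lieberman's trick.  Indeed,
  the automorphism $(u,g)\mapsto(2u,g)$ of $\overline\Pi$ acts on
  $E_2^{p,q}$ by the scalar $2^q$.  It commutes with the
  differentials, and these change $q$, so they all vanish.

  The representation $\Lambda^qU^*$ is completely reducible, so its
  invariants form a direct summand.  Consequently
  $H^p(SL_m(\Q))\otimes(\Lambda^qU^*)^{SL_m}$ embeds in
  $E_2^{p,q}=E_\infty^{p,q}$.

  We may assume that $\sum_K\beta_K\omega^K$ is homogeneous.  Suppose
  that some $\beta_K$ is non-zero, and let $p$ be the least degree of
  a non-zero $\beta_K$.  The spectral sequence is multiplicative.
  Hence the class of $\sum_K\beta_K\omega^K$ lies in filtration $p$,
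  and its image in $E_\infty^{p,*}$ is
  \begin{align*}
    \sum_{\deg\beta_K=p}[\beta_K]\otimes\omega^K .
  \end{align*}
  This is non-zero by Theorem~\ref{BorelYang} and
  Lemma~\ref{Monomials}.
\end{proof}

\section{Independence of rigid classes}
\label{Rigid}

We now combine the last two sections.  Triples and admissibility are
as in Definition~\ref{Triples}, and by the weight of a triple we mean
$|J|$.

\begin{thm}[{\bf Independence theorem}]\label{Independence}
  The classes $\Delta(\chi^\epsilon h_Im_J)$ of the admissible triples
  $(\epsilon,I,J)$ are linearly independent in $H^*(B\Gamma_n^+)$.
  Those with $\epsilon=0$ are linearly independent in
  $H^*(B\Gamma_n)$.

  More generally, fix $\epsilon$ and let $\zeta=\sum a_{I,J}\,
  \chi^\epsilon h_Im_J$ be a linear combination over arbitrary
  triples.  If, among the triples with $a_{I,J}\neq0$, one of least
  weight is admissible, then $\Delta(\zeta)\neq 0$.
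\end{thm}

\begin{proof}
  The deck transformation of $B\Gamma_n^+\to B\Gamma_n$ fixes the
  classes coming from $H^*(WO_n)$ and changes the sign of $\chi$.  A
  linear relation therefore splits according to $\epsilon$, and it is
  enough to prove the last assertion.

  Let $(\epsilon,I_0,J_0)$ be an admissible triple of least weight
  with $a_{I_0,J_0}\neq0$.  Write $J_0=(j_1,\ldots,j_\ell)$ and put
  $m=n-2\ell$.  Since $|J_0|\geq2\ell$, the first inequality in
  (\ref{Admissible}) gives $m\geq\ell$.  As $m=n$ when $\ell=0$, we
  have $m\geq1$ in all cases.  We use the foliation of
  Section~\ref{Foliations} with these values of $m$ and $\ell$.

  By Proposition~\ref{Forms}, the class $f^*\Delta(\zeta)$ is
  represented by a polynomial expression
  \begin{align*}
    \sum_L\theta_L\,e^L,\qquad\theta_L\in B_m,
  \end{align*}
  in $e_1,\ldots,e_\ell$.  We compute its coefficient for
  $L_0=(j_1+\epsilon,\ldots,j_\ell+\epsilon)$.

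  The factor $\chi^\epsilon$ contributes $\chi_V^\epsilon(e_1\cdots
  e_\ell)^\epsilon$.  The factor $m_J$ contributes the monomial
  symmetric function of type $J$ in the $e_a$, which is homogeneous of
  degree $|J|\geq|J_0|$.  The factor $h_I$ contributes $b_I$ plus
  terms of positive degree in the $e_a$.  Thus only triples with
  $|J|=|J_0|$ can contribute to $\theta_{L_0}$, and they do so only
  through $b_I$.  The monomial $e_1^{j_1}\cdots e_\ell^{j_\ell}$
  occurs in no monomial symmetric function other than the one of type
  $J_0$.  Hence
  \begin{align*}
    \theta_{L_0}=\sum_Ia_{I,J_0}\,\chi_V^\epsilon\,b_I .
  \end{align*}

  If $I$ is not contained in $[3,m]$ then $b_I=0$.  The remaining
  forms $\chi_V^\epsilon b_I$ are distinct members of the basis of
  Proposition~\ref{InvariantForms}.  We claim that $I_0\subset[3,m]$.
  This is clear if $I_0$ is empty.  Otherwise $J_0$ is non-empty, and
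  every $i\in I_0$ is an odd integer with
  \begin{align*}
    1\leq\ell\leq n-|J_0|<i\leq m .
  \end{align*}
  This proves the claim, and it follows that $\theta_{L_0}\neq0$.

  Integration along the fibres of $Y\to X$ commutes with $d$ and with
  the action of $\Pi$.  It therefore defines a map $H^*(Y_\Pi)\to
  H^{*-2\ell}(\Pi)$.  By Lemmas~\ref{Integration} and~\ref{Monomials},
  this map sends $f^*\Delta(\zeta)$ to the class of
  \begin{align*}
    \sum_{|K|\leq m}\beta_K\,\omega^K,\qquad
    \beta_K=\kappa_{k_1+1}\cdots\kappa_{k_\ell+1}\;\theta_{K+(1,\ldots,1)} .
  \end{align*}
  Take $K_0=L_0-(1,\ldots,1)$.  By (\ref{Admissible}) we have
  \begin{align*}
    |K_0|=|J_0|+(\epsilon-1)\ell\leq n-2\ell=m,
  \end{align*}
  and $\beta_{K_0}$ is a non-zero multiple of $\theta_{L_0}$.
  Proposition~\ref{Detection} shows that the class is non-zero, and
  so $\Delta(\zeta)\neq0$.
\end{proof}

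\begin{rem}
  Fix $J$ and a non-empty $I$.  The class $h_Im_J$ is defined in the
  codimensions $n$ with $\max(|J|,\max I)\leq n<\min I+|J|$.  The
  theorem shows that it is non-zero in all of them, with the possible
  exception of the lowest $2\ell(J)$.
\end{rem}

\begin{cor}[{\bf Existence of rigid classes}]\label{Existence}
  Let $n=5$ or $n\geq7$.  Then $H^*(WO_n)$ contains rigid secondary
  classes which are linearly independent in $H^*(B\Gamma_n)$.  There
  are at least $2^{(n-3)/2}-1$ of them if $n$ is odd, and at least
  $2^{(n-6)/2}-1$ if $n$ is even.  Every non-trivial linear
  combination of them is non-zero on some smooth manifold with a
  foliation of codimension $n$.
\end{cor}

\begin{proof}
  For $n$ odd take $J=(n-1)$ and any non-empty
  $I\subset\{3,5,\ldots,n-2\}$.  For $n$ even take $J=(n-2)$ and any
  non-empty $I\subset\{5,7,\ldots,n-3\}$.  The triples $(0,I,J)$ are
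  admissible and satisfy $\min I+|J|\geq n+2$.

  A non-zero class in $H^*(B\Gamma_n)$ is non-zero for some Haefliger
  structure on a closed manifold $M$, by Thom's theorem on the
  representation of homology classes.  That structure is induced from
  its graph, which is a foliation of codimension $n$ on a
  neighbourhood of $M$ in the normal bundle \cite{Haefliger}.
\end{proof}

In this corollary one may replace $m_{(2k)}$ by $p_1^k$.  Indeed,
$m_{(2k)}$ occurs in $p_1^k$ with coefficient one, and the last part
of Theorem~\ref{Independence} applies.  For $n=5$ we obtain the class
$h_3p_1^2$ of the Introduction.

\begin{cor}[{\bf Non-vanishing of the characteristic map}]
  The characteristic map
  \begin{align*}
    \gamma:HP^*(\Hn,SO(n))\longrightarrow HP^*\big(C_c^\infty(P)\rtimes G\big)
  \end{align*}
  is injective on the span of the classes $\Theta(\chi^\epsilon
  h_Im_J)$ of the admissible triples.  In particular it is injective
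  on the span of the rigid classes of Corollary~\ref{Existence}.
\end{cor}

\begin{proof}
  Combine Theorem~\ref{Independence} with
  Proposition~\ref{Translation}.
\end{proof}

A rigid class extends one step up in codimension.  The theorem also
determines, up to an additive constant, how far a non-trivial
secondary class can extend.  By a secondary monomial of $WO_N$ we mean
a product $h_Ic$, where $I\neq\emptyset$ and $c$ is a monomial in the
$c_i$ of weight greater than $N-\min I$.  Together with the Pontryagin
classes these span $H^*(WO_N)$, by Vey's computation \cite{Godbillon}.

\begin{cor}
  If $n\leq N\leq2n-6$, then some secondary monomial of $WO_N$ has
  non-zero image in $H^*(B\Gamma_n)$.  If $N\geq2n$, then none does.
\end{cor}

\begin{proof}
  In the first case $n\geq 6$.  For $n$ odd,
  $h_{n-2}\,p_1^{(n-1)/2}$ is a secondary monomial whenever $n\leq
  N\leq2n-4$.  For $n$ even, $h_{n-3}\,p_1^{(n-2)/2}$ is one whenever
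  $n\leq N\leq 2n-6$.  Both are non-zero on $B\Gamma_n$ by
  Theorem~\ref{Independence}.  If $N\geq 2n$, then either $\min I>n$
  or $c$ has weight greater than $n$, so $h_Ic$ restricts to zero in
  $WO_n$.
\end{proof}

The case $\epsilon=1$ has a consequence for the primary classes.

\begin{cor}
  Let $n\geq4$ be even.  The highest degree in which
  $H^*(BSO(n))\to H^*(B\Gamma_n^+)$ is non-zero is either $3n-4$ or
  $3n$.
\end{cor}

\begin{proof}
  The triple $(1,\emptyset,(n-2))$ is admissible, and its class has
  degree $3n-4$.  The source is spanned by the classes $\chi^\epsilon
  m_J$, and these map to zero for $|J|>n$ by Bott's vanishing theorem.
  Among the remaining ones, the only degree above $3n-4$ is $3n$.
\end{proof}

We end with a locally homogeneous foliation of a closed manifold which
has a non-zero rigid class.  It needs neither orbifolds nor
Theorem~\ref{BorelYang}.

\begin{exm}
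  Let $D$ be a central division algebra of degree $5$ over $\Q$, and
  let $\mathcal O\cong\Z^{25}$ be an order in $D$.  Let $\Gamma$ be a
  torsion-free subgroup of finite index in the group of units of
  $\mathcal O$ of reduced norm one.  Then $\Gamma$ is a cocompact
  lattice in $SL_5(\R)$, and left multiplication on $\mathcal O$
  embeds it in $SL_{25}(\Z)$.  Over $\R$ this representation is the
  sum of five copies of the standard one, which gives an equivariant
  embedding $S_5\to S_{25}$.

  Take $m=25$ and $\ell=1$, and replace $\Sigma$ by the round sphere
  $S^2$.  Lemma~\ref{Connections} and Proposition~\ref{Forms} hold
  without change.  Divide $S_5\times U\times S^2$ by the
  transformations (\ref{Action}) with $g\in\Gamma$, with $k$ and $l_1$
  integral, and with $r_1=0$.  The quotient $M$ is a sphere bundle
  over a torus bundle over $\Gamma\backslash S_5$.  It is a closed
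  manifold of dimension $66$, with a real analytic foliation of
  codimension $27$ which preserves a transverse volume.

  The class $h_5p_1^{12}\in H^{57}(WO_{27})$ is rigid, since
  $5+24=27+2$.  On the submanifold $z=0$ we have $e_1=-\omega_1$ and
  $\omega_1^{26}=0$, so there the class is represented by
  $b_5\,\omega_1^{24}$.  Multiplying by the closed form $\omega_1$ and
  integrating over the tori gives $\pm25!\,b_5$.  By
  Proposition~\ref{InvariantForms}, the restriction of $b_5$ to $S_5$
  is a non-zero invariant form.  It is harmonic on the closed manifold
  $\Gamma\backslash S_5$, and hence not exact.  Therefore
  $h_5p_1^{12}\neq0$ in $H^{57}(M)$, for this foliation and for every
  smooth deformation of it.
\end{exm}

\end{document}
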